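\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[top=3.5cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}

\title{Scaling limits of Cayley graphs with arbitrary generating sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem*{thmm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bG}{\mathbf{G}}
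\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
Tessera and Tointon have shown that if $(\Gamma_n,S_n)$ is a sequence of locally finite Cayley graphs with $|S_n^n|\ll n^D|S_n|$, then its scaling limits at scales $m_n\gg n$ have dimension at most $D$. We prove a sharp form of this theorem for arbitrary generating sets of arbitrary groups, with no finiteness or topological assumption. Suppose that $S_n^n$ is covered by $o(n^{d+1})$ translates of a bounded power of $S_n$. Then $(\Gamma_n,d_{S_n}/m_n)$ is relatively compact for the Gromov--Hausdorff topology if and only if $m_n$ times the exponential growth rate of $S_n$ stays bounded, and the spaces that occur as cluster points are exactly the homogeneous sub-Finsler manifolds of dimension at most $d$. This applies to locally compact groups, to vertex-transitive graphs of any degree and to all homogeneous geodesic spaces. Nilprogressions are not available in this generality, and we replace them by an induction on scales and a topological lower bound for volume.
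\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper begins with the following theorem of Gromov.

\begin{thmm}[\cite{gromov}]
A finitely generated group in which the size of the ball of radius $n$ is bounded by a polynomial in $n$ has a nilpotent subgroup of finite index.
\end{thmm}

Gromov's proof shrinks the Cayley graph and extracts a limit in the Gromov--Hausdorff (GH) topology. Pansu \cite{pansu} identified this limit as a Carnot group. Breuillard, Green and Tao \cite{bgt} later showed that a single large ball with $|S^n|\le n^D|S|$ is enough for Gromov's conclusion. This hypothesis involves only one radius, so one may let the group vary with $n$. Benjamini, Finucane and Tessera \cite{bft} proved that the scaling limits of such a sequence are nilpotent Lie groups, and Tessera and Tointon bounded their dimension.

\begin{theorem}[{\cite[Theorem 1.2]{tt}}]\label{thm:tt}
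Suppose that the finite symmetric generating sets $S_n\subset\Gamma_n$ satisfy $|S_n^n|\ll n^D|S_n|$, and let $m_n\gg n$. Then $(\Gamma_n,d_{S_n}/m_n)$ is GH-relatively compact. Its cluster points are connected nilpotent Lie groups with left-invariant sub-Finsler metrics, and have dimension at most $D$.
\end{theorem}

The same authors have since extended the theory to locally finite vertex-transitive graphs \cite{tt.trof}. In \cite{tt.balls} they reach the sharp threshold for finite $S$: if $|S^n|\le\eps(d)n^{d+1}|S|$ for some large $n$, then the larger balls are modelled on nilpotent Lie groups of dimension at most $d$. Applications to scaling limits are announced there. Zamora \cite{zamora} has shown that limits of spaces with discrete, almost transitive groups of isometries are nilpotent groups.

All of this work depends on discreteness, through the description of finite approximate groups in \cite{bgt}. Without discreteness, two parts of Theorem \ref{thm:tt} fail. Round spheres of radius $n$ show that the limit need not be a group. Hyperbolic planes of curvature $-1/n^2$ show that there need not be a limit when $m_n/n\to\infty$. We shall see that the bound on the dimension survives in full generality, and that exponential growth is the only obstruction to the existence of limits.

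\bigskip
\noindent\textsc{Main new results.} From now on a \emph{Cayley graph} $(\Gamma,S)$ is any group with any symmetric generating set containing the identity. In a homogeneous metric space, write $N(R,r)$ for the least number of closed balls of radius $r$ that cover a closed ball of radius $R$. The \emph{entropy} of the space is
\[
h=\lim_{r\to\infty}\limsup_{R\to\infty}\frac{\log N(R,r)}{R}.
\]
For finite $S$ this is the exponential growth rate of $|S^R|$. Given a sequence of spaces, we write $N_n$ and $h_n$. A \emph{homogeneous sub-Finsler manifold} is a connected manifold $L/K$, with $L$ a Lie group and $K$ a compact subgroup, whose metric is the path metric of an invariant norm on an invariant bracket-generating distribution.

\begin{theorem}\label{thm:main}
Let $d\ge0$ and $\rho\ge1$ be integers, let $(\Gamma_n,S_n)$ be a sequence of Cayley graphs such that
\begin{equation}\label{eq:hyp}
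N_n(n,\rho)=o(n^{d+1}),
\end{equation}
and let $m_n\gg n$.
\begin{itemize}
\item[(i)] The sequence $(\Gamma_n,d_{S_n}/m_n)$ is GH-relatively compact if and only if $\limsup h_nm_n<\infty$.
\item[(ii)] Every cluster point is a homogeneous sub-Finsler manifold of dimension at most $d$.
\end{itemize}
Conversely,
\begin{itemize}
\item[(iii)] every homogeneous sub-Finsler manifold of dimension at most $d$ is the limit of $(\Gamma_n,d_{S_n}/n)$ for some sequence satisfying \eqref{eq:hyp}.
\end{itemize}
\end{theorem}

\begin{remarks*}
The group $\Z^{d+1}$ shows that $o(n^{d+1})$ cannot be weakened to $O(n^{d+1})$. In (i) and (ii) the radius $n$ may be replaced by any sequence of radii $R_n$, and we prove them in that form. When $h_nm_n\to\infty$ the ultralimits of the sequence are not locally compact, and we make no claim about their dimension. Nor do we generalise the bound on the homogeneous dimension that \cite{tt} obtains from the absolute hypothesis $|S_n^n|\ll n^D$.
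\end{remarks*}

Call $(G,S)$ a \emph{locally compact Cayley graph} if $G$ is a locally compact Hausdorff group and $S$ is a compact neighbourhood of the identity. We write $\mu$ for a left Haar measure. In this setting the hypothesis can be given in terms of volume.

\begin{corollary}\label{cor:lc}
Let $(G_n,S_n)$ be locally compact Cayley graphs such that $\mu(S_n^n)=o(n^{d+1})\mu(S_n)$, and let $m_n\gg n$. Then conclusions \textup{(i)} and \textup{(ii)} of Theorem \ref{thm:main} hold. If the $G_n$ are totally disconnected, then $h_n=0$ for all large $n$, and every cluster point is a connected nilpotent Lie group with a left-invariant sub-Finsler metric.
\end{corollary}

Theorem \ref{thm:tt} is the discrete case, with $d=\lfloor D\rfloor$. Taking $G_n$ to be an automorphism group gives its analogue for locally finite vertex-transitive graphs.

\bigskip
\noindent\textsc{Application to homogeneous spaces.} Theorem \ref{thm:main} applies verbatim to homogeneous geodesic spaces and to connected vertex-transitive graphs of any degree (see Section \ref{sec:background}). In the following two situations the condition on the entropy holds automatically.

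\begin{corollary}\label{cor:spaces}
Let $(X_n)$ be a sequence of homogeneous geodesic spaces or of connected vertex-transitive graphs.
\begin{itemize}
\item[(a)] If $X_n$ is bounded and is covered by $o(\diam(X_n)^{d+1})$ balls of radius $\rho$, put $m_n=\diam(X_n)$.
\item[(b)] If $N_n(n,\rho)\ll n^D$, put $m_n=n/\log n$ and $d=\lfloor D\rfloor$.
\end{itemize}
In either case $(X_n,d_{X_n}/m_n)$ is GH-relatively compact, and every cluster point is a homogeneous sub-Finsler manifold of dimension at most $d$.
\end{corollary}

The scale in (b) is optimal. Indeed, the hyperbolic plane of curvature $-(\log n/n)^2$ has $N(n,1)\ll n^3$ and entropy $\log n/n$.

\bigskip
\noindent\textsc{Further growth of locally doubling sets.} The compactness in Theorem \ref{thm:tt} comes from a result of Breuillard and Tointon \cite[Theorem 1.1]{bt}, by which doubling of a finite generating set at one large scale persists at all larger scales. In general, doubling persists up to the scale $1/h$ and no further.

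\begin{theorem}\label{thm:persist}
For every $\kappa\ge1$ there exist $r_0$ and $C$ with the following property. Let $(\Gamma,S)$ be a Cayley graph with $N(2,1)<\infty$, and suppose that $N(2r,r)\le\kappa$ for some integer $r\ge r_0$. Then for every integer $m\ge r$ we have
\[
hm\le\log N(2m,m)\le C(1+hm).
\]
\end{theorem}

The constants are independent of $N(2,1)$, which is finite for every locally compact Cayley graph. Our proof does not make them effective.

\bigskip
\noindent\textsc{Notation.} We write $x\ll y$ or $x=O(y)$ if $x\le Cy$ for a constant $C$, and subscripts record the parameters on which $C$ may depend. The word length of $g$ is $|g|_S$, and $d_S(g,g')=|g^{-1}g'|_S$. Radii in Cayley graphs are rounded down to integers. For a metric space $X$ we write $X/t$ for $X$ with its metric divided by $t$. Dimension means topological dimension. A \emph{$(C,C)$-quasi-isometry} is a map with $C$-dense image that distorts distances by at most a factor $C$ and an additive error $C$. The identity component of $L$ is $L^0$.

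\bigskip
\noindent\textsc{Overview of the paper.} Sections \ref{sec:background} and \ref{sec:GH} collect background. In Section \ref{sec:overview} we reduce the theorems to four propositions. Section \ref{sec:lc} passes from arbitrary groups to locally compact ones, using a construction of Krupi\'nski and Pillay. Sections \ref{sec:models} and \ref{sec:algebra} adapt Hrushovski's Lie models and the Gleason lemmas of \cite{bgt}, and use them to control entropy. The structure theorem of \cite{bgt} is not used. In Section \ref{sec:dim} we show that the dimension of the limit cannot increase with the scale, and in Section \ref{sec:volume} we show that dimension forces volume growth.

\section{Background on homogeneous spaces}\label{sec:background}

Let $(\Gamma,S)$ be a Cayley graph and let $r\in\N$. If $S^{2r}\subset FS^r$ then $S^{(j+1)r}\subset F^jS^r$ for all $j$. Hence
\begin{equation}\label{eq:cover}
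N(R,r)\le N(2r,r)^{R/r}\qquad\text{and}\qquad hr\le\log N(2r,r).
\end{equation}
We also have $N(R,r)\le N(R,r')N(r',r)$. So if $N(2,1)<\infty$, the entropy can be computed with $r=1$. In the locally compact case, a maximal family of disjoint translates of $S^r$ centred in $S^R$ gives the second of the inequalities
\begin{equation}\label{eq:haar}
\frac{\mu(S^R)}{\mu(S^r)}\le N(R,r),\qquad N(R,2r)\le\frac{\mu(S^{R+r})}{\mu(S^r)}.
\end{equation}
If two Cayley graphs $X,X'$ are $(C,C)$-quasi-isometric, there is an integer $C'=O_C(1)$ such that
\begin{equation}\label{eq:qi}
N_{X'}(R,r)\le N_X(C'R,r/C')\qquad(R\ge r\ge C').
\end{equation}
In particular their entropies agree up to a factor $O_C(1)$.

Suppose that $\Gamma$ acts transitively by isometries on a geodesic space $X$, and fix $o\in X$ and $\eps>0$. The set
\begin{equation}\label{eq:S}
S=\{g\in\Gamma:d_X(o,go)\le\eps\}
\end{equation}
satisfies $S^j=\{g:d_X(o,go)\le j\eps\}$ for $j\ge1$. Thus $N_{(\Gamma,S)}(R,r)=N_X(R\eps,r\eps)$ for $R,r\in\N$, and the orbit map from $(\Gamma,\eps d_S)$ onto $X$ changes distances by at most $\eps$. The same holds for a connected vertex-transitive graph, with $\eps=1$. This transfers our results, and \eqref{eq:cover}, to such spaces.

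Let $\MM$ be the class of proper, homogeneous, geodesic metric spaces of finite dimension. The next theorem combines results of Montgomery and Zippin \cite{mz}, Berestovskii \cite{ber} and Mitchell \cite{mitchell}; see \cite{ledonne} for an account that covers sub-Finsler metrics.

\begin{theorem}\label{thm:classical}
The members of $\MM$ are exactly the homogeneous sub-Finsler manifolds. If $Y\in\MM$, then $\Isom(Y)$ is a Lie group with finitely many components and compact stabilisers. As $t\to0$, the space $Y/t$ GH-converges to a sub-Finsler Carnot group of the same dimension as $Y$.
\end{theorem}

In a Carnot group of dimension $k$, the ball of radius $r$ has measure proportional to $r^Q$ for some $Q\le k^2$, so $N(2,\frac12)\le9^{k^2}$. Put $\kappa_k=2\cdot9^{k^4}$. It follows that if $Y\in\MM$ and $\dim Y\le k$ then
\begin{equation}\label{eq:small}
N_Y(2t,t)\le\kappa_k\qquad\text{for all sufficiently small }t.
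\end{equation}

\begin{theorem}[Guivarc'h \cite{gui}, Jenkins \cite{jenkins}, Breuillard \cite{br}]\label{thm:typeR}
Let $L$ be a Lie group with finitely many components and Lie algebra $\fl$. If $\ad v$ has purely imaginary spectrum for every $v\in\fl$, then $L$ has polynomial growth. If $L$ has polynomial growth, there is an integer $Q\le(\dim L)^2$ such that $\mu(B^t)/t^Q$ has a positive finite limit for every compact symmetric generating neighbourhood $B$ of the identity.
\end{theorem}

We use two forms of the Gleason--Yamabe theorem \cite{mz}. A locally compact group with no small subgroups is a Lie group. A locally compact group $H$ with $H/H^0$ compact has a compact normal subgroup whose quotient is a Lie group with finitely many components. We also recall that in a Lie group $L$ with finitely many components, every compact subgroup lies in a compact subgroup $K^*$ such that $L/K^*$ is diffeomorphic to a Euclidean space \cite[Chapter XV]{hochschild}.

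\begin{lemma}\label{lem:carnot}
The sub-Finsler Carnot groups of a given dimension $k$ form a GH-compact family.
\end{lemma}
\begin{proof}
Given a sequence of such groups, we may assume that they all have the same rank $p$. Write them as $F/\exp I_j$, where $F$ is the free $k$-step nilpotent Lie group of rank $p$ with a norm on its first layer, and $I_j$ is a graded ideal inside the derived subalgebra. By John's theorem we may choose these identifications so that the norms are uniformly equivalent. After passing to a subsequence, the norms converge, and $I_j$ converges in the Grassmannian to a graded ideal $I$. The metrics $d_j$ on $F$ then converge with bi-Lipschitz constants tending to $1$. So the pseudometrics $\min_{z\in\exp I_j}d_j(x,yz)$ converge locally uniformly to the one defining $F/\exp I$, which has dimension $k$.
\end{proof}

\section{GH-limits and ultralimits}\label{sec:GH}

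We use Gromov's distance $d_{GH}$ between pointed metric spaces. It is the infimum of those $\eps<\frac12$ (or $\frac12$, if there are none) for which the two spaces embed isometrically in a common space with their base points $\eps$-close and with the $1/\eps$-ball about each base point within $\eps$ of the other space. Base points play no role for homogeneous spaces. A \emph{cluster point} of a sequence is a proper space that is the limit of a subsequence, and a sequence is \emph{GH-relatively compact} if each of its subsequences has a cluster point. By Gromov's criterion, $(\Gamma_n,d_{S_n}/m_n)$ is relatively compact if and only if $\limsup_nN_n(Rm_n,\eps m_n)<\infty$ for all $R,\eps>0$.

Fix a non-principal ultrafilter $\omega$ on $\N$. The phrase ``almost every $n$'' refers to $\omega$, as do the symbols $\le_\omega$, $\ll_\omega$, $o_\omega$ and $\to_\omega$. A \emph{scale} is a sequence $s=(s_n)$ of positive integers with $s_n\to_\omega\infty$. Given a sequence of Cayley graphs, we write $Y_s$ for the ultralimit of $(\Gamma_n,d_{S_n}/s_n)$. It is complete, homogeneous and geodesic. For $r'>r$, the definition of the ultralimit gives
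\begin{equation}\label{eq:transfer}
N_n(Rs_n,rs_n)\le_\omega M\ \Longrightarrow\ N_{Y_s}(R,r)\le M\ \Longrightarrow\ N_n(Rs_n,r's_n)\le_\omega M.
\end{equation}
If $Y_s$ is proper then it is the GH-limit of the sequence along $\omega$. Every cluster point is an ultralimit for a suitable $\omega$.

\begin{definition}
A pair of scales $a\le_\omega b$ is a \emph{doubling range} if there are a constant $M$ and a sequence $a_n'=o_\omega(a_n)$ such that, for almost every $n$, we have $N_n(2r,r)\le M$ for all integers $r\in[a_n',b_n]$.
\end{definition}

If $a\le_\omega s\le_\omega b$ for such a range, then $N_{Y_s}(2r,r)\le M$ for all $r\le1$. Hence $Y_s$ is proper and has Hausdorff dimension at most $\log_2M$. In particular $Y_s\in\MM$ and $\dim Y_s\le\log_2M$.

\section{Overview of the argument}\label{sec:overview}

In this section we deduce our results from four propositions. The first allows us to work with locally compact groups.

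\begin{prop}\label{prop:lc}
There is an absolute constant $C$ such that every Cayley graph with $N(2,1)<\infty$ is $(C,C)$-quasi-isometric to a locally compact Cayley graph.
\end{prop}

The second says that doubling well below the scale $1/h$ propagates a little further. Its constants depend on the sequence, so it cannot simply be iterated.

\begin{prop}\label{prop:step}
Let $(G_n,S_n)$ be locally compact Cayley graphs, and let $s$ be a scale with $N_n(2s_n,s_n)\ll_\omega1$. Suppose that $h_ns_n\to_\omega0$, or that the $G_n$ are totally disconnected. Then there exist $M$ and $t_0$ such that $N_n(2ts_n,ts_n)\le_\omega M$ for each integer $t\ge t_0$.
\end{prop}

The last two propositions stop the constants from deteriorating: the doubling constant of a limit is controlled by its dimension, and the dimension does not increase with the scale. The first of them is a uniform doubling statement of the kind conjectured for compact Lie groups by Eldredge, Gordina and Saloff-Coste \cite{egs}.

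\begin{prop}\label{prop:uniform}
For each $k$ there is $M_k$ such that every $Y\in\MM$ of dimension at most $k$ and entropy $0$ satisfies $N_Y(2r,r)\le M_k$ for all $r>0$.
\end{prop}

\begin{prop}\label{prop:range}
Let $a\le_\omega b$ be a doubling range for a sequence of locally compact Cayley graphs $(G_n,S_n)$, and let $k\le\dim Y_b$ be a non-negative integer. Then
\begin{itemize}
\item[(i)] $\dim Y_a\ge k$;
\item[(ii)] $\mu(S_n^{b_n})\gg_\omega(b_n/a_n)^k\mu(S_n^{a_n})$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:persist}]
The first inequality is \eqref{eq:cover}. For the second, Proposition \ref{prop:lc} with \eqref{eq:cover} and \eqref{eq:qi} reduces us to locally compact Cayley graphs; the scales $m=O(r)$ lost in this reduction are covered by \eqref{eq:cover}. It is then enough to bound $N(2m,m)$ when $hm\le1$. Indeed, if $hm>1$ then $s=\max\{r,\lfloor1/h\rfloor\}$ satisfies $s\le m$ and $1/s\le2h$, so that $N(2m,m)\le N(2s,s)^{4hm}$.

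If there is no such bound, there are locally compact Cayley graphs and scales $r\le m$ with
\[
N_n(2r_n,r_n)\le\kappa,\qquad h_nm_n\le1,\qquad N_n(2m_n,m_n)\to\infty.
\]
By \eqref{eq:cover}, every scale $s\le m$ with $N_n(2s_n,s_n)\ll_\omega1$ satisfies $s_n=o_\omega(m_n)$, and so $h_ns_n\to_\omega0$. In particular Proposition \ref{prop:step} applies at the scale $r$. By a diagonal argument and \eqref{eq:cover}, there are constants $M',t_0$ and a scale $a\le m$ with $r_n=o_\omega(a_n)$ such that $N_n(2j,j)\le M'$ for all $j\in[t_0r_n,a_n]$.

Put $k=\dim Y_a$ and $M=\max\{M',M_k^2\}$. Let $b_n\in[a_n,m_n]$ be maximal such that $N_n(2j,j)\le M$ for all $j\in[t_0r_n,b_n]$. Then $h_nb_n\to_\omega0$ and $b_n<_\omega m_n$, so $N_n(2b_n+2,b_n+1)>_\omega M$. Proposition \ref{prop:range} (i) gives $\dim Y_b\le k$. Proposition \ref{prop:step} at the scale $b$, with \eqref{eq:transfer} and \eqref{eq:cover}, shows that $Y_b$ has entropy $0$. So $N_{Y_b}(2,\frac12)\le M_k^2$ by Proposition \ref{prop:uniform}. As $Y_b=Y_{b+1}$, it follows from \eqref{eq:transfer} that $N_n(2b_n+2,b_n+1)\le_\omega M$, a contradiction.
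\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $k=d+1$, and suppose that $N_n(R_n,\rho)=o(R_n^k)$ and $m_n\gg R_n$. Note that $R_n\to\infty$. For large $n$, Proposition \ref{prop:lc} applies to $(\Gamma_n,S_n^\rho)$. A uniform quasi-isometry changes entropy by a bounded factor, preserves Gromov's criterion, and induces a bi-Lipschitz homeomorphism of ultralimits. In view of Theorem \ref{thm:classical}, we may therefore assume that our Cayley graphs are locally compact. Replace $S_n$ by a bounded power, and $R_n,m_n$ by comparable integers. By \eqref{eq:haar} and \eqref{eq:qi} we may then assume that $m_n\ge R_n$ and
\[
\eps_n:=\frac{\mu(S_n^{R_n})}{R_n^k\,\mu(S_n)}\to0.
\]

Choose powers $\tau_n$ of $5$ that tend to infinity so slowly that $\eps_n\tau_n^{2k}\to0$. Since $\eps_n\ge R_n^{-k}$, we have $\tau_n=o(R_n)$. Let $j_n$ be the least power of $5$ with $j_n\ge\tau_n$ and $\mu(S_n^{5j_n})\le5^k\mu(S_n^{j_n})$, or $\infty$ if there is none. Every power $j$ of $5$ in $[\tau_n,j_n]$ satisfies
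\begin{equation}\label{eq:below}
\mu(S_n^j)\ge(j/\tau_n)^k\mu(S_n).
\end{equation}
If also $j\le R_n$, this forces $j\le\eps_n^{1/k}\tau_nR_n=o(R_n/\tau_n)$. Taking the largest such $j$ shows that $j_n=o(R_n/\tau_n)$. By \eqref{eq:haar} we have $N_n(4j_n,2j_n)\le5^k$. So for large $n$, Theorem \ref{thm:persist} gives
\begin{equation}\label{eq:above}
h_nm\le\log N_n(2m,m)\le C(1+h_nm)\qquad(m\ge2j_n).
\end{equation}
Together with \eqref{eq:cover} and Gromov's criterion, this proves (i).

For (ii), write a given cluster point as $Y_m$. Then $h_nm_n\ll_\omega1$ by \eqref{eq:cover} and \eqref{eq:transfer}. Put $a_n=\tau_nj_n$, so that $a\le_\omega R\le m$. By \eqref{eq:above} the pair $a,m$ is a doubling range, and so $Y_m\in\MM$. Suppose that $\dim Y_m\ge k$. Then $\dim Y_R\ge k$ by Proposition \ref{prop:range} (i). Part (ii) of that proposition and \eqref{eq:below} give
\[
\mu(S_n^{R_n})\gg_\omega(R_n/a_n)^k\mu(S_n^{a_n})\ge\tau_n^{-2k}R_n^k\,\mu(S_n),
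\]
contrary to the choice of $\tau_n$.

For (iii), let $Y=L/K$ be given, and let $U\subset T_oY$ be the unit ball of its sub-Finsler norm. Let $U'\subset T_oY$ be a $K$-invariant Euclidean ball, and let $d_j$ be the invariant Finsler metric with unit ball $U+j^{-1}U'$. A uniform limit of paths with speed at most $1$ for $d_j$, as $j\to\infty$, has speed at most $1$ for $d_Y$. Hence $d_j$ increases to $d_Y$, locally uniformly by Dini's theorem. For each $j$ we have $N_{(Y,d_j)}(1,1/n)\le C_jn^d$ for all $n$. Let $j(n)\to\infty$ so slowly that $C_{j(n)}=o(n)$. Take $\Gamma_n=L$, and define $S_n$ by \eqref{eq:S} with the metric $d_{j(n)}$ and $\eps=1/n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spaces}]
Apply Theorem \ref{thm:main} with $R_n=m_n$. In case (a) we have $h_n=0$. In case (b) we have $N_n(m_n,\rho)\ll n^D=o(m_n^{d+1})$, and \eqref{eq:cover} with $r=\lfloor n/2\rfloor$ gives $h_n\ll\log n/n$.
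\end{proof}

We prove Corollary \ref{cor:lc} at the end of Section \ref{sec:algebra}.

\section{Reduction to locally compact groups}\label{sec:lc}

Hrushovski \cite{hr2} showed that every approximate subgroup has a locally compact model in a generalised sense, and Krupi\'nski and Pillay \cite{kp} obtained such a model as a quotient of an Ellis group. The group below is theirs. We repeat the construction in order to check that it gives a quasi-isometry with absolute constants.

\begin{proof}[Proof of Proposition \ref{prop:lc}]
Let $\beta\Gamma$ be the space of ultrafilters on $\Gamma$, with the associative product $pq=\lim_{g\to p}gq$; see \cite{hs}. The maps $p\mapsto pq$ for $q\in\beta\Gamma$, and $q\mapsto gq$ for $g\in\Gamma$, are continuous. Let $\Sigma=\bigcup_r\overline{S^r}$, an open subsemigroup. Each $S^r$ is covered by finitely many translates of $S$, so for every $p\in\Sigma$ we can choose $\pi(p)\in\Gamma$ with $\pi(p)S\in p$. Put $\delta(p,q)=d_S(\pi(p),\pi(q))$ and $|p|=|\pi(p)|_S$. A subset of $\Sigma$ is relatively compact exactly when it is bounded for $|\cdot|$.

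For $p$-almost every $g$ we have $d_S(g,\pi(p))\le1$ and $\pi(pq)S\in gq$. The latter implies $d_S(\pi(pq),g\pi(q))\le2$. Hence
\begin{equation}\label{eq:ellis}
\big|\delta(pq,pq')-\delta(q,q')\big|\le4,\qquad\big|\delta(p,pq)-|q|\big|\le3.
\end{equation}
In particular, $p\mapsto pq$ is a proper map of $\Sigma$.

Every non-empty closed $\Gamma$-invariant subset of $\Sigma$ meets the compact set $\overline S$, so there is a minimal one, say $\Omega$. It is a left ideal, and minimality gives $\Omega q=\Omega$ for all $q\in\Omega$. For $q\in\Omega$ the set $\{p\in\Omega:pq=q\}$ is thus a non-empty compact semigroup. By the Ellis--Numakura lemma it contains an idempotent $u$. We have $pu=p$ for all $p\in\Omega=\Omega u$. The semigroup $E=u\Omega$ has identity $u$, and it has left inverses because $\Omega a\ni u$ for $a\in E$. So $E$ is a group.

By \eqref{eq:ellis} we have $|u|\le3$, and $\delta(uq,q)\le\delta(uuq,uq)+4=4$ for all $q$. Thus $d_S(\pi(ugu),g)\le9$ for all $g\in\Gamma$. We conclude that
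\begin{equation}\label{eq:rough}
\pi(E)\text{ is $9$-dense in }\Gamma,\qquad\big|d_S(\pi(a),\pi(b))-|a^{-1}b|\big|\le3\quad(a,b\in E).
\end{equation}

The group $E$ acts on $\Omega$ on the right by homeomorphisms. Give $E$ the topology generated by the sets $[U,V]=\{a:Ua\cap V\ne\varnothing\}$, with $U,V$ open in $\Omega$. Translations and inversion permute these sets, so they are homeomorphisms. For $U=\Omega\cap\overline S$, the symmetric neighbourhood $W=[U,U]$ of $u$ satisfies $|a|\le7$ for all $a\in W$, by \eqref{eq:ellis}. The closure of a set $F\subset E$ lies in $FW$, so taking closures increases $\sup|\cdot|$ by $O(1)$.

We claim that closed bounded subsets of $E$ are compact (though perhaps not Hausdorff). A bounded net in $E$ has a subnet $a_i$ that converges in $\Omega$ to some $q$. Suppose that $uq\in[U,V]$, so that some $p\in\Omega$ has $pu\in U$ and $pq\in V$. By continuity there is $g\in\Gamma$ with $gu\in U$ and $gq\in V$. Then $(gu)a_i=ga_i\in V$ eventually, so $a_i\in[U,V]$. Thus $a_i\to uq$ in $E$, proving the claim.

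Let $H$ be the intersection of the closures of all open neighbourhoods of $u$ in $E$. It is symmetric, invariant under conjugation, and contained in $\overline W$. If $V\subset E$ is open and $v\in V$, then $H\subset\overline{Vv^{-1}}$. Hence $HV\subset\overline V$, and so $H\overline V\subset\overline V$. It follows that $H$ is a normal subgroup. It also follows that $G=E/H$ is Hausdorff: if $u\in V$ and $a\notin\overline V$, then $V$ and $E\setminus\overline V$ have disjoint open images. The image of $\overline W$ is a compact neighbourhood of the identity in $G$, and multiplication in $G$ is separately continuous. By Ellis's theorem \cite{ellis}, these properties make $G$ a locally compact topological group.

Let $F=\{a\in E:|a|\le22\}$, and let $T\subset G$ be the image of $\overline{F\cup F^{-1}}$. This is a compact symmetric neighbourhood of the identity, and $|\cdot|=O(1)$ on its preimage in $E$. So \eqref{eq:rough} gives $d_S(\pi(a),\pi(b))\ll d_T(aH,bH)+1$. Conversely, replace each interior vertex of a geodesic from $\pi(a)$ to $\pi(b)$ by a point of $\pi(E)$ within distance $9$. Then \eqref{eq:rough} gives $d_T(aH,bH)\le d_S(\pi(a),\pi(b))+1$. Hence $T$ generates $G$, and $\pi$ induces the required quasi-isometry.
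\end{proof}

\section{Lie models}\label{sec:models}

From now on $(G_n,S_n)$ is a sequence of locally compact Cayley graphs. In this section and the next we fix a scale $s$. Let $\bG$ be the group of those elements $g=(g_n)$ of the ultraproduct $\prod_\omega G_n$ for which $|g|=\lim_\omega|g_n|_{S_n}/s_n$ is finite. A subset of $\bG$ is \emph{bounded} if $|\cdot|$ is bounded on it. It is \emph{internal} if it has the form $\bE=\prod_\omega E_n$, and \emph{open} if moreover the $E_n$ are open. We use \emph{saturation}: a countable family of internal sets with the finite intersection property has a common point.

\begin{definition}
A \emph{model} is a surjective homomorphism $\phi$ from $\bG$ to a metrisable locally compact group $L$ with the following properties.
\begin{itemize}
\item[(M1)] A subset of $\bG$ is bounded if and only if its image is relatively compact.
\item[(M2)] For each neighbourhood $U$ of $1$ in $L$ there are a neighbourhood $U'$ of $1$ and an open internal set $\bW$ such that $\phi^{-1}(U')\subset\bW\subset\phi^{-1}(U)$.
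\end{itemize}
It is a \emph{Lie model} if $L$ is a Lie group with finitely many components.
\end{definition}

Taking finite unions of translates in (M2), we see that whenever a compact set $F$ lies in an open set $U\subset L$, some open internal set lies between $\phi^{-1}(F)$ and $\phi^{-1}(U)$. Hence the quotient of a model by a compact normal subgroup is again a model. By saturation, a decreasing sequence of bounded internal sets $\bE_j$ has compact images, and $\phi(\bigcap\bE_j)=\bigcap\phi(\bE_j)$. The sets
\[
B_t=\phi(\{g:|g|\le t\})\qquad(t\ge0)
\]
are therefore compact and symmetric. They satisfy $B_tB_{t'}=B_{t+t'}$ and $B_t=\bigcap_{t'>t}B_{t'}$, and their union is $L$. So $K=B_0$ is a compact subgroup, and $\ell(y)=\min\{t:y\in B_t\}$ defines an invariant metric on $L/K$.

The existence of Lie models is due to Hrushovski \cite{hr1} for finite sets; see also \cite{bgt,mw}, and \cite{carolino} for locally compact groups. We include a proof, since we need the sets in (M2) to be open. It starts from a lemma of Sanders \cite{sanders}.

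\begin{lemma}\label{lem:sanders}
Let $A$ be a symmetric, open, relatively compact neighbourhood of $1$ in a locally compact group, with $\mu(A^2)\le\kappa\mu(A)$, and let $q\in\N$. Then there is a symmetric open set $T\ni1$ such that $T^q\subset A^4$ and $A$ is covered by $O_{\kappa,q}(1)$ left translates of $T$.
\end{lemma}
\begin{proof}
Normalise $\mu(A)=1$. For $0<t\le1$, let $f(t)\in[1,\kappa]$ be the infimum of $\mu(BA)$ over open $B\subset A$ with $\mu(B)\ge t$. Iterating the map $t\mapsto t'=t^2/8\kappa$, we find $t\gg_{\kappa,q}1$ with $f(t')>f(t)-1/4q$. Choose an open $B\subset A$ with $\mu(B)\ge t$ and $\mu(BA)<f(t)+1/4q$, and let $T=\{g:\mu(gB\cap B)>t'\}$.

If $g\in T$ then $gBA\cap BA\supset(gB\cap B)A$, so $\mu(gBA\setminus BA)<1/2q$. Hence $gBA$ meets $BA$ for every $g\in T^q$, which gives $T^q\subset A^4$. Now let $p=\lceil2\kappa/t\rceil$. If $a_1,\dots,a_p\in A$ satisfied $a_i^{-1}a_j\notin T$ for all $i\ne j$, we would have $\kappa\ge\mu(\bigcup a_iB)\ge pt-\binom p2t'>\kappa$. So a maximal family with this property has fewer than $p$ members, and the translates $a_iT$ cover $A$.
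\end{proof}

\begin{prop}\label{prop:exist}
\textup{(a)} If $N_n(2s_n,s_n)\ll_\omega1$, then there is a Lie model.

\textup{(b)} If $Y_s\in\MM$, then there is a Lie model with $L\le\Isom(Y_s)$ and $(L/K,\ell)=Y_s$.
\end{prop}
\begin{proof}
(a) Call a bounded, symmetric, open internal set containing $1$ \emph{large} if every bounded set is covered by finitely many of its left translates. The interiors of the sets $S_n^{s_n+1}$ form a large set, by \eqref{eq:cover}. Conjugates of large sets are large. If $\bT_1,\dots,\bT_p$ are large then so is $\bigcap\bT_i^2$, because a set $\bigcap x_i\bT_i$ containing $z$ lies in $z\bigcap\bT_i^2$.

We construct sets $\bW_1,\bW_2,\dots$, each the fourth power of a large set, such that $g^{-1}\bW_{j+1}^2g\subset\bW_j$ whenever $|g|\le j$. Given $\bW_j$, Lemma \ref{lem:sanders} provides a large $\bT$ with $\bT^{18}\subset\bW_j$. Cover $\{|g|\le j\}$ by finitely many sets $x_i\bT$, and put $\bW_{j+1}=(\bigcap_ix_i\bT^2x_i^{-1})^4$.

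The intersection of the $\bW_j$ is a normal subgroup. Their images form a base at $1$ for a metrisable group topology on the quotient $H$. Bounded subsets of $\bG$ have totally bounded images, and left Cauchy sequences in $H$ converge by saturation. A compact subset of $H$ is covered by finitely many translates of the image of $\bW_1$. So $H$ is locally compact and $\bG\to H$ is a model.

The image of $K$ in the totally disconnected group $H/H^0$ lies in a compact open subgroup. The preimage of that subgroup in $H$ is an open set containing $K$, so it contains $B_t$ for some $t>0$. As $B_t$ generates $H$, the group $H/H^0$ is compact. The Gleason--Yamabe theorem now gives a Lie model.

(b) The group $\bG$ acts transitively on $Y_s$. Let $\phi:\bG\to\Isom(Y_s)$ be this action and let $L$ be its image. Let $E_{j,n}$ be the set of $g\in G_n$ that move every point of $S_n^{js_n}$ by at most $s_n/j$. When $s_n\ge j$ this is a neighbourhood of $1$, since $S_n^{js_n}$ is compact. So the interior of $E_{j,n}^2$ contains $E_{j,n}$. The sets of isometries that move every point of the $j$-ball of $Y_s$ by less than $1/j$ form a base at $1$, so these interiors verify (M2). If $f$ lies in the closure of $L$, choose $g_j$ with $\phi(g_j)^{-1}f$ in the $j$th of these basic sets. The sets $g_j\bE_j$ then have the finite intersection property, and a common point is mapped to $f$. Thus $L$ is closed, and hence is a Lie group. It has finitely many components because it acts transitively on a connected manifold with compact stabilisers. Finally, $|g|=d_{Y_s}(o,\phi(g)o)$, which gives (M1) and the description of $\ell$.
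\end{proof}

The next lemma is an adaptation of an argument of Berestovskii \cite{ber}.

\begin{lemma}\label{lem:cont}
In a Lie model, $B_t$ is a neighbourhood of $1$ for every $t>0$. In particular, $\ell$ is continuous.
\end{lemma}
\begin{proof}
Write $\fl=\fk\oplus\mathfrak p$, where $\fk$ is the Lie algebra of $K$ and $\mathfrak p$ is $\Ad(K)$-invariant. Choose $\eps$ so that $v\mapsto\exp(v)K$ embeds the ball $\{|v|\le2\eps\}$ of $\mathfrak p$. By compactness, $\ell(\exp v)\ge c>0$ for $v\in\mathfrak p$ with $\eps\le|v|\le2\eps$. Taking powers, we get $\ell(\exp v)\ge c|v|/2\eps$ for all $v\in\mathfrak p$ with $|v|\le\eps$.

The sets $B_t$ shrink to $K$, and $\ell$ has midpoints. So any two points of $L/K$ are joined by an $\ell$-geodesic $\gamma$, and $\gamma$ is Lipschitz for an invariant Riemannian metric. At a time $t$ where $\gamma$ is differentiable, write $\gamma(t)=yK$ and $\gamma(t+1/j)=y\exp(v_j/j)K$, with $v_j\to v$ in $\mathfrak p$. Then $\exp(v_j/j)\in B_{1/j}$. Taking powers and limits, we find that $v$ belongs to
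\[
V=\{v\in\fl:\exp(t'v)\in B_{|t'|}\text{ for all }t'\in\R\}.
\]
This set contains $\fk$ and is $\Ad(K)$-invariant. The subalgebra it generates therefore defines an invariant foliation of $L/K$, to which every geodesic is almost everywhere tangent. So there is only one leaf, and $V$ generates $\fl$. The lemma follows from Chow's theorem.
\end{proof}

\begin{lemma}\label{lem:back}
Suppose that a Lie model $L$ has polynomial growth, and that $\dim L/K\le k$. Then $N_n(2ts_n,ts_n)\le_\omega\kappa_k$ for every sufficiently large integer $t$.
\end{lemma}
\begin{proof}
After factoring out a compact normal subgroup, $L$ acts faithfully on the connected manifold $L/K$ and preserves a Riemannian metric. So $\dim L\le k^2$. Apply Theorem \ref{thm:typeR} to $B_1$. For large $t$ we get $\mu(B_{9t/4})\le\kappa_k\mu(B_{t/4})$, so $B_{2t}$ is covered by $\kappa_k$ translates of $B_{t/2}$. The kernel of $\phi$ is bounded, say by $R$. Hence $\{|g|\le2t\}$ is covered by $\kappa_k$ translates of $\{|g|\le t/2+R\}$, and this suffices once $t>2R$.
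\end{proof}

\section{The Lie algebra of a model}\label{sec:algebra}

Fix a Lie model $\phi:\bG\to L$, with Lie algebra $\fl$. In this section, statements about $G_n$ hold for almost every $n$, and constants may depend on the model but not on $n$. We show that the part of $\fl$ that is not nilpotent comes from one-parameter subgroups of the $G_n$. Closely related results on limits of isometry groups are due to N\'u\~nez-Zimbr\'on, Santos-Rodr\'iguez and Zamora \cite{nsz} and to Zamora \cite{zamora2}.

\begin{prop}\label{prop:algebra}
There are compact normal subgroups $H_n\lhd G_n$ such that $\prod_\omega H_n\subset\ker\phi$ and $G_n/H_n$ is a Lie group, with Lie algebra $\g_n$, say. There are also an $\Ad(L)$-invariant ideal $\fa\subset\fl$ and linear isomorphisms $\iota_n:\fa\to\g_n$ such that
\begin{itemize}
\item[(i)] $\fl/\fa$ is nilpotent;
\item[(ii)] $\phi\big((\exp t_n\iota_nv)_n\big)=\exp tv$ whenever $v\in\fa$ and $t_n\to_\omega t\in\R$;
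\item[(iii)] $\iota_n^{-1}\Ad(g_n)\iota_n\to_\omega\Ad(\phi(g))|_\fa$ for every $g\in\bG$.
\end{itemize}
\end{prop}

Choose a norm on $\fl$ such that $\exp$ is a diffeomorphism on $\{|v|<100\}$ and the sets $U_t=\exp\{|v|<t\}$ satisfy $U_2^4\subset U_{10}$. If $t\le10$ and $y,y^2,\dots,y^q\in U_t$, then $y\in U_{t/q}$. Fix a symmetric open internal set $\bA$ with $\phi^{-1}(U_1)\subset\bA\subset\phi^{-1}(U_2)$. As in \cite{bgt}, define the \emph{escape norm} of $g\in G_n$ by
\[
\|g\|=\inf\{1/j:j\in\N,\ g^i\in A_n\text{ for }0\le i<j\}.
\]
Thus $\|g\|=1$ if $g\notin A_n$. For $g\in\bG$ and an integer $j\ge2$ we have
\begin{equation}\label{eq:near}
\|g_n\|\le_\omega1/j\ \Longrightarrow\ \phi(g)\in U_{2/(j-1)}.
\end{equation}
Call an internal set \emph{thick} if it contains the preimage of a neighbourhood of $1$. For each thick $\bW$ there is $q$ such that $g,\dots,g^q\in A_n^4$ implies $g\in W_n$. Consequently
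\begin{equation}\label{eq:trap}
g^i\in A_n^4\text{ for }0\le i<j\ \Longrightarrow\ g^i\in W_n\text{ for }0\le i<j/q.
\end{equation}
Let $q_0$ be the value of $q$ for $\bW=\bA$. Given $R$, we can apply \eqref{eq:trap} to a thick set whose conjugates by elements of length at most $R$ all lie in $\bA$. This gives
\begin{equation}\label{eq:conj}
\|y^{-1}gy\|\ll_R\|g\|\qquad(|y|_{S_n}\le Rs_n).
\end{equation}

For a bounded function $\Phi$ on $G_n$, write $\partial_g\Phi(x)=\Phi(x)-\Phi(g^{-1}x)$, and let $|\Phi|$ be the supremum norm. The function $g\mapsto|\partial_g\Phi|$ is subadditive, and
\begin{equation}\label{eq:ident}
\partial_{gg'}=\partial_g+\partial_{g'}-\partial_g\partial_{g'},\qquad\partial_{g^j}=j\partial_g-\sum_{i=0}^{j-1}\partial_{g^i}\partial_g.
\end{equation}
The following lemma and its proof are Gleason's, in the form given in \cite[\S8]{bgt}.

\begin{lemma}\label{lem:gleason}
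There is a function $\Phi$ on $G_n$ such that $\|g\|\ll|\partial_g\Phi|\ll\|g\|$ for all $g\in G_n$, and $|\partial_g\partial_{g'}\Phi|\ll\|g\|\|g'\|$ for all $g\in G_n$ and $g'\in A_n$.
\end{lemma}
\begin{proof}
We omit the index $n$, and assume $A\ne G$, since otherwise a constant function will do. Normalise $\mu(A)=1$. As finitely many translates of $\bA$ cover $\bA^3$, we have $\mu(A^3)\le\kappa$ for a constant $\kappa$. A \emph{bump} is a Borel function $G\to[0,1]$ that equals $1$ on $A$ and vanishes outside $A^2$.

Given bumps $\psi$ and $\eta$, let $\Phi(x)=\int\psi(y)\eta(y^{-1}x)\,d\mu(y)$. Then $0\le\Phi\le\kappa$ and $\Phi(1)\ge1$, and $\Phi$ vanishes outside $A^4$. So $g^i\in A^4$ whenever $i|\partial_g\Phi|<1$, and \eqref{eq:trap} gives
\begin{equation}\label{eq:G1}
\|g\|\le q_0|\partial_g\Phi|.
\end{equation}
Moreover, $\partial_g\partial_{g'}\Phi(x)=\int\partial_{g'}\psi(y)\,\partial_{y^{-1}gy}\eta(y^{-1}x)\,d\mu(y)$, so
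\begin{equation}\label{eq:G2}
|\partial_g\partial_{g'}\Phi|\le\kappa\,|\partial_{g'}\psi|\sup_{y\in A^3}|\partial_{y^{-1}gy}\eta|\qquad(g'\in A).
\end{equation}

For $\eps\ge0$, let $\zeta_\eps(g)$ be the infimum of $\sum(\|g_i\|+\eps)$ over all factorisations $g=g_1\cdots g_r$ with $r\ge0$. Let $a_\eps=\inf_{g\notin A}\zeta_\eps(g)\ge\eps$. Whenever $a_\eps>0$, the function
\[
\psi_\eps(x)=\max\Big\{0,\ 1-\inf_{y\in A}\zeta_\eps(xy^{-1})/a_\eps\Big\}
\]
is a bump with $|\partial_g\psi_\eps|\le\zeta_\eps(g)/a_\eps$. It is Borel because each set $\{\psi_\eps>t\}$ is a union of translates of $A$. We claim that $a_0\gg1$.

Put $p=\lceil2\kappa q_0\rceil$. Choose a thick symmetric open set $\bV$ with $\bV^p\subset\bA$, and let $\eta=\frac1p\sum_{i=0}^{p-1}1_{V^iA}$. This is a bump, and $|\partial_v\eta|\le1/p$ for $v\in V$. Choose a thick $\bW$ with $y^{-1}\bW y\subset\bV$ for all $y\in\bA^3$, and let $q$ be as in \eqref{eq:trap}. Take $\eps>0$ and form $\Phi$ from $\psi_\eps$ and $\eta$. If $j\ge1$ and $qj\|g\|<1$, then $g^i\in W$ for $0\le i\le j$. So \eqref{eq:ident} and \eqref{eq:G2} give $|\partial_g\Phi|\le\kappa/j+\kappa\zeta_\eps(g)/pa_\eps$. Take $j$ as large as possible, or use $|\partial_g\Phi|\le\kappa$ if there is no such $j$. We obtain
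\[
|\partial_g\Phi|\le\big(2\kappa q+\kappa/pa_\eps\big)(\|g\|+\eps)\qquad(g\in G).
\]
By subadditivity we may replace $\|g\|+\eps$ by $\zeta_\eps(g)$ here. Now apply \eqref{eq:G1} and take the infimum over $g\notin A$. This gives $1/q_0\le2\kappa qa_\eps+\kappa/p$, and so $a_\eps\ge1/(4\kappa qq_0)$. Letting $\eps\to0$ proves the claim.

Thus $|\partial_g\psi_0|\ll\|g\|$. Form $\Phi$ from $\psi=\eta=\psi_0$. Then $|\partial_g\Phi|\le2\kappa|\partial_g\psi_0|$, and the other estimates follow from \eqref{eq:G1}, \eqref{eq:G2} and \eqref{eq:conj}.
\end{proof}

In particular, $\|g_1\cdots g_r\|\ll\sum\|g_i\|$. Let $J=(J_n)$ be any scale, and let $\bG_J$ be the set of $x\in\bG$ for which $\nu(x)=\lim_\omega J_n\|x_n\|$ is finite. This is a normal subgroup of $\bG$, by \eqref{eq:conj}. For $x\in\bG_J$, it follows from \eqref{eq:near} that $t\mapsto\phi(x^{\lfloor tJ\rfloor})$ is a continuous one-parameter subgroup of $L$. We write it as $\exp(t\Theta_J(x))$. More generally, $\phi((x_n^{j_n})_n)=\exp(t\Theta_J(x))$ whenever $j_n/J_n\to_\omega t\in\R$. The choice of $\bA$ gives
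\begin{equation}\label{eq:theta}
\nu(x)\le|\Theta_J(x)|\le2\nu(x).
\end{equation}
Clearly $\Theta_J(gxg^{-1})=\Ad(\phi(g))\Theta_J(x)$.

\begin{lemma}\label{lem:hom}
The map $\Theta_J:\bG_J\to(\fl,+)$ is a homomorphism.
\end{lemma}
\begin{proof}
Let $x,y\in\bG_J$, let $t>0$ be small, and put $j=\lfloor tJ\rfloor$. By \eqref{eq:ident} and Lemma \ref{lem:gleason}, both $\partial_{(xy)^j}\Phi$ and $\partial_{x^jy^j}\Phi$ are within $O(t^2)$ of $j(\partial_x+\partial_y)\Phi$. So $z=(xy)^{-j}x^jy^j$ has $|\partial_z\Phi|\ll t^2$, and hence $\|z\|\ll t^2$. By \eqref{eq:near}, $\phi(z)\in U_{O(t^2)}$. Now differentiate at $t=0$.
\end{proof}

Let $\fr$ be the last term of the lower central series of $\fl$, so that $[\fl,\fr]=\fr$ and $\fl/\fr$ is nilpotent. Let $\Lambda_J$ be the closure of $\Theta_J(\bG_J)$.

\begin{lemma}\label{lem:resid}
If every $J_n$ is a power of $2$, then $\fr\subset\Lambda_J$.
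\end{lemma}
\begin{proof}
Fix a basis $(v_i)$ of $\fr$ with $|v_i|\le\frac14$. Consider the span of the brackets $[w_1,[w_2,\dots,[w_e,v_i']\dots]]$, where $e=\dim\fl$, the $w_j$ range over $\fl$, and the $v_i'$ are given vectors. This span lies in $\fr$, and equals $\fr$ when $v_i'=v_i$. So there is $\delta\in(0,\frac14)$ such that it equals $\fr$ whenever $|v_i'-v_i|\le\delta$ for all $i$. Choose internal sets $\bE_i$ lying between the preimages of $\exp\{|v-v_i|\le\delta/2\}$ and $\exp\{|v-v_i|<\delta\}$. Call an integer $j$ \emph{$n$-good} if for each $i$ there is $x\in G_n$ with $\|x\|\le1/j$ and $x^j\in E_{i,n}$. Each fixed $j$ is $n$-good for almost every $n$, as we see by lifting $\exp(v_i/j)$.

Suppose that $J$ is a scale with $J_n$ $n$-good for almost every $n$. By \eqref{eq:theta}, $\Lambda_J$ then contains vectors $v_i'$ with $|v_i'-v_i|\le\delta$. Now $\Lambda_J$ is a closed $\Ad(L)$-invariant subgroup of $\fl$. Its identity component $\Lambda_J^0$ is a subspace, and the connected group $L^0$ acts trivially on the discrete group $\Lambda_J/\Lambda_J^0$. Hence $[\fl,\Lambda_J]\subset\Lambda_J^0$, and so $\fr\subset\Lambda_J^0$. Since $\Theta_{2J}=2\Theta_J$, we also have $\fr\subset\Lambda_{2J}$. So for each $i$ there is $x$ with $|\Theta_{2J}(x)-v_i|<\delta/2$. By \eqref{eq:theta}, these elements show that $2J_n$ is $n$-good for almost every $n$.

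It remains to see that, for almost every $n$, all powers of $2$ are $n$-good. If not, let $2J_n$ be the least one that is not. Then $J$ is a scale, and the previous paragraph gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:algebra}]
Let $H_n=\{g:\|g\|=0\}$. This is a subgroup by Lemma \ref{lem:gleason}, and it is normal by \eqref{eq:conj}. By \eqref{eq:trap} it contains every subgroup lying in $A_n^2$. In particular it contains its own closure, so it is compact, and the image of $A_n$ in $G_n/H_n$ contains no non-trivial subgroup. So $G_n/H_n$ is a Lie group. By \eqref{eq:near}, $\phi$ descends to a Lie model of these quotients, and we may assume that $H_n$ is trivial. Compactness then shows that the sets $\{\|g\|\le1/j\}$ form a base of neighbourhoods of $1$ in $G_n$.

For $X\in\g_n$, put $\|X\|=\inf\{1/T:\exp tX\in A_n\text{ for }|t|\le T\}$. This function is homogeneous. For fixed $n$ it is bounded below by a norm, because $\overline{A_n}$ contains no non-trivial one-parameter subgroup. Say that a sequence $X=(X_n)$ \emph{lifts} $v\in\fl$ if $(\exp t_nX_n)_n$ lies in $\bG$ and has image $\exp tv$ whenever $t_n\to_\omega t\in\R$. If $\|X_n\|\ll_\omega1$, then $X$ lifts $\Theta_J(\exp(X/J))$ for any scale $J$. Conversely, if $X$ lifts $v$ then, as in \eqref{eq:theta},
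\begin{equation}\label{eq:lift}
\lim_\omega\|X_n\|\le|v|\le2\lim_\omega\|X_n\|.
\end{equation}
Let $\fa$ be the set of vectors that have a lift.

Suppose that $X$ lifts $v$ and $X'$ lifts $v'$. By the Lie product formula we can choose $J_n\ge n$ so large that, for $|t|\le n$, the elements
\[
\exp t(X_n+X_n')\qquad\text{and}\qquad\big(\exp(X_n/J_n)\exp(X_n'/J_n)\big)^{\lfloor tJ_n\rfloor}
\]
differ by a factor of escape norm at most $1/n$. Lemma \ref{lem:hom} and \eqref{eq:near} then show that $X+X'$ lifts $v+v'$. Also $(c_nX_n)$ lifts $cv$ if $c_n\to_\omega c\in\R$, and $(\Ad(g_n)X_n)$ lifts $\Ad(\phi(g))v$. So $\fa$ is an $\Ad(L)$-invariant subspace, and hence an ideal.

Lifts of a basis of $\fa$ define linear maps $\iota_n:\fa\to\g_n$ such that $(\iota_nv_n)$ lifts $\lim_\omega v_n$ for every bounded sequence $v_n$. This gives (ii). By \eqref{eq:lift} we have $\|\iota_nv\|\ge|v|/3$ for all $v$, so $\iota_n$ is injective. If $\iota_n$ were not surjective, we could choose $X_n$ with $\|X_n\|\le2$ and $\|X_n-\iota_nv\|\ge1$ for all $v\in\fa$. But $X$ would lift some $v\in\fa$, and then $(X_n-\iota_nv)$ would lift $0$, contradicting \eqref{eq:lift}. For (iii), note that $w_n=\iota_n^{-1}\Ad(g_n)\iota_nv$ is bounded and that $(\iota_nw_n)$ lifts $\Ad(\phi(g))v$.

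Finally, choose powers $J_n\ge n$ of $2$ so large that every $x\in G_n$ with $\|x\|\le n/J_n$ has the form $\exp(X/J_n)$, with $\|\exp(tX/J_n)\|\le1/n$ for $0\le t\le1$. For $x\in\bG_J$, the resulting sequence $X$ lifts $\Theta_J(x)$. So $\Lambda_J\subset\fa$, and (i) follows from Lemma \ref{lem:resid}.
\end{proof}

We can now transfer exponential growth from the model to the groups $G_n$. The restriction on the eigenvalues in the next lemma serves to exclude hyperbolic automorphisms of tori.

\begin{lemma}\label{lem:entropy}
Let $(G,S)$ be a locally compact Cayley graph of entropy $h$, with $G$ a Lie group. Let $g\in G$, and suppose that every eigenvalue $\alpha$ of $\Ad(g)$ satisfies $|\alpha-1|<1$. If $\Ad(g)$ has spectral radius $\lambda>1$, then $2h|g|_S\ge\log\lambda$.
\end{lemma}
\begin{proof}
Let $P$ be an irreducible invariant subspace for an eigenvalue of modulus $\lambda$. It has dimension $1$ or $2$, and $\Ad(g)$ multiplies some Euclidean norm on $P$ by $\lambda$. Since no eigenvalue has modulus $\lambda^2$, we have $[P,P]=0$. So the closure of $\exp P$ is a group $\R^a\times\mathbb T^b$ normalised by $g$. On the Lie algebra of $\mathbb T^b$, the map $\Ad(g)-1$ is an integer matrix of spectral radius less than $1$, and is therefore nilpotent. Hence $P$ is not contained in this Lie algebra. By irreducibility $P$ injects into $\R^a$, so $\exp:P\to G$ is a proper homomorphism.

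Choose a non-zero $v\in P$ with $\exp([0,1]v)\subset S$. The segment $[0,1]\Ad(g)^jv$ has length $\lambda^j|v|$, and its exponential lies in $S^{2j|g|_S+1}$. The preimages in $P$ of the translates of $S$ have uniformly bounded diameter. Thus $N(2j|g|_S+1,1)\gg\lambda^j$ as $j\to\infty$.
\end{proof}

\begin{prop}\label{prop:poly}
If $h_ns_n\to_\omega0$, or if the $G_n$ are totally disconnected, then every Lie model has polynomial growth. In the second case $\fl$ is nilpotent.
\end{prop}
\begin{proof}
In the second case $\g_n=0$, so $\fa=0$, and the claims follow from Proposition \ref{prop:algebra} (i) and Theorem \ref{thm:typeR}. In the first case, suppose that $L$ does not have polynomial growth. Then some $\ad v$ has an eigenvalue with positive real part. This eigenvalue occurs on $\fa$, because $\fl/\fa$ is nilpotent. Scale $v$ so that all eigenvalues of $e^{\ad v}$ lie in the disc $|\alpha-1|<1$, and choose $g\in\bG$ with $\phi(g)=\exp v$. By Proposition \ref{prop:algebra} (iii), Lemma \ref{lem:entropy} applies to the image of $g_n$ in $G_n/H_n$, with $\lambda$ bounded away from $1$. The entropy of $G_n/H_n$ is at most $h_n$, and $|g_n|_{S_n}\ll_\omega s_n$. So $h_ns_n\gg_\omega1$, a contradiction.
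\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Combine Propositions \ref{prop:exist} (a) and \ref{prop:poly} with Lemma \ref{lem:back}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lc}]
By \eqref{eq:haar} we have $N_n(n,3)\le N_n(n-1,2)\le\mu(S_n^n)/\mu(S_n)$, so Theorem \ref{thm:main} applies. Now let the $G_n$ be totally disconnected. The derivation of \eqref{eq:above} applies directly to $(G_n,S_n)$. If $h_n>0$ for infinitely many $n$, choose $\omega$ supported on those $n$ and put $s_n=\max\{2j_n,\lfloor1/h_n\rfloor\}$. Then $h_ns_n\ge\frac12$, and $N_n(2s_n,s_n)$ is bounded. But Proposition \ref{prop:step} and \eqref{eq:cover} give $th_ns_n\le_\omega\log M$ for every large $t$, which is absurd.

By Propositions \ref{prop:exist} (b) and \ref{prop:poly}, a connected nilpotent Lie group acts faithfully and transitively on each cluster point, with compact stabilisers. Compact subgroups of such a group are central, so the stabilisers are trivial.
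\end{proof}

\section{The dimension of the limit}\label{sec:dim}

Dimension is not in general lower semicontinuous in the GH topology, but it is so on $\MM$. We need a version of this fact that does not presuppose a limit.

\begin{prop}\label{prop:semi}
Let $Y_n\in\MM$ have dimension at most $k$. Let $G_n=\Isom(Y_n)$, and define $S_n$ by \eqref{eq:S} with $\eps=1/n$. Then every Lie model at the scale $s_n=n$ has $\dim L/K\le k$. In particular, if $Y_n$ converges to $Y\in\MM$, then $\dim Y\le k$.
\end{prop}
\begin{proof}
The last statement follows from the first and Proposition \ref{prop:exist} (b). For the first, put $e=\dim L/K$. We shall imitate a chart of $L/K$ by a continuous map $[0,1]^e\to Y_n$.

Let $\fa$ be as in Proposition \ref{prop:algebra}, and put $K'=K\cap L^0$. The group $L^0$ acts unipotently on $\fl/\fa$, so its compact subgroup $K'$ acts trivially. Hence $\fa$ has a complement that is fixed pointwise by $K'$. We may therefore choose $v_1,\dots,v_p\in\fa$, and vectors $v_{p+1},\dots,v_e$ fixed by $K'$, that together project to a basis of $\fl/\fk$. After scaling them, the map
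\[
F(t)=\exp(t_1v_1)\cdots\exp(t_ev_e)K
\]
embeds $[0,1]^e$ in $L/K$. By Lemma \ref{lem:cont}, the images of opposite faces are at $\ell$-distance at least $4c$, for some $c>0$.

For $i\le p$, let $\gamma_{i,n}$ be a one-parameter subgroup of $G_n$ that projects to $t\mapsto\exp(t\iota_nv_i)$. Now let $i>p$ and $\delta>0$. By Lemma \ref{lem:cont} there is $q$ such that $\ell(\exp tv_i)<\delta$ for $|t|\le1/q$. Choose $g\in\bG$ with $\phi(g)=\exp(v_i/q)$ and $|g|<\delta$. Take a piecewise geodesic path in $Y_n$ that passes through $g_n^jo$ at time $j/q$ for $0\le j\le q$. As $G_n\to Y_n$ is a fibre bundle, this path lifts to a continuous path $\gamma_{i,n}:[0,1]\to G_n$ starting at $1$.

The internal set $\prod_\omega\gamma_{i,n}([0,1])$ has compact image, and this image lies in $L^0$. Otherwise we could cover the internal set by open internal subsets of $\phi^{-1}(L^0)$ and $\phi^{-1}(L\setminus L^0)$, and these would disconnect almost every $\gamma_{i,n}([0,1])$. So if $t_n\in[0,1]$ and $t_n\to_\omega t$, then
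\[
\phi\big((\gamma_{i,n}(t_n))_n\big)\in\exp(tv_i)\,(B_{2\delta}\cap L^0).
\]
As $\delta\to0$, the compact sets $B_{2\delta}\cap L^0$ decrease to $K'$, which commutes with $\exp(\R v_j)$ for all $j>p$. Put $\sigma_n(t)=\gamma_{1,n}(t_1)\cdots\gamma_{e,n}(t_e)$. By uniform continuity, if $\delta$ is small enough then $\phi((\sigma_n(t^{(n)}))_n)K$ is within $c$ of $F(\lim_\omega t^{(n)})$ for every sequence $t^{(n)}\in[0,1]^e$.

Since $\ell(\phi(g))\le|g|$, for almost every $n$ the continuous map $t\mapsto\sigma_n(t)o$ takes opposite faces of $[0,1]^e$ to subsets of $Y_n$ at distance at least $c$. If $\dim Y_n<e$, its image has a finite open cover of multiplicity at most $e$ by sets of diameter less than $c$. The preimages of these sets cover the cube with multiplicity at most $e$, and none of them meets two opposite faces. This contradicts Lebesgue's covering theorem. So $e\le k$.
\end{proof}

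\begin{proof}[Proof of Proposition \ref{prop:uniform}]
Suppose not. After rescaling, there are $Y_n\in\MM$ of dimension at most $k$ and entropy $0$ with $N_{Y_n}(2,1)\to\infty$. By \eqref{eq:small} there is a largest $r_n\in\{1,\frac12,\frac14,\dots\}$ with $N_{Y_n}(2r_n,r_n)\le\kappa_k$, and $r_n\to0$ by \eqref{eq:cover}. Form the Cayley graphs of Proposition \ref{prop:semi} from the spaces $Y_n/r_n$. They have entropy $0$ and satisfy $N_n(2n,n)\le\kappa_k$. So they have a Lie model at the scale $n$, by Proposition \ref{prop:exist} (a). This model has polynomial growth by Proposition \ref{prop:poly}, and $\dim L/K\le k$ by Proposition \ref{prop:semi}. Lemma \ref{lem:back} now gives $N_{Y_n}(2tr_n,tr_n)\le_\omega\kappa_k$ for some power $t>1$ of $2$, contrary to the maximality of $r_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:range} (i)]
If $b_n\ll_\omega a_n$ then $Y_a$ is a rescaling of $Y_b$, so we may assume that $a_n=o_\omega(b_n)$. Let $M$ be the constant of the doubling range, and let $\CC$ be the family of sub-Finsler Carnot groups whose dimension lies in $[k,\log_2M]$. It is compact by Lemma \ref{lem:carnot}. So by Proposition \ref{prop:semi} there is $\eps>0$ such that every $Y\in\MM$ with $d_{GH}(Y,\CC)\le\eps$ has dimension at least $k$.

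Call an integer $r$ \emph{$n$-regular} if $(G_n,d_{S_n}/r)$ is at distance less than $\eps$ from $\CC$. Suppose that $a\le_\omega s\le_\omega b$ and $\dim Y_s\ge k$. The tangent cone of $Y_s$ belongs to $\CC$, by Theorem \ref{thm:classical}. So there is a constant $t\in(0,\frac12)$ such that $\lfloor ts_n\rfloor$ is $n$-regular for almost every $n$.

Taking $s=b$, we see that $[a_n,b_n]$ contains an $n$-regular integer for almost every $n$. Let $s_n$ now denote the least one. Then $d_{GH}(Y_s,\CC)\le\eps$, so $\dim Y_s\ge k$, and so some $\lfloor ts_n\rfloor$ is again $n$-regular. Minimality forces $\lfloor ts_n\rfloor<_\omega a_n$. Hence $Y_a$ is a rescaling of $Y_s$.
\end{proof}

\section{Volume growth and dimension of the limit}\label{sec:volume}

It remains to prove Proposition \ref{prop:range} (ii). Estimating the growth separately at each scale would lose a factor $(b_n/a_n)^{o(1)}$, which is too much for the sharp hypothesis \eqref{eq:hyp}. Instead we take a cube at the top scale and refine it, skeleton by skeleton, until it is visible at the bottom scale. We then count its points as in the proof of Besicovitch's inequality. The refinement needs the intermediate limits to be contractible, and we first show that this fails at only finitely many scales.

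Throughout, $a\le_\omega b$ is a doubling range and $1\le k\le\dim Y_b$; the case $k=0$ is trivial.

\begin{lemma}\label{lem:drop}
Let $s,s'$ be scales between $a$ and $b$ with $s_n=o_\omega(s_n')$. If $Y_s$ is not contractible, then $\dim Y_{s'}<\dim Y_s$.
\end{lemma}
\begin{proof}
Write $Y_s=L/K$ with $L=\Isom(Y_s)$, and choose a compact subgroup $K^*\supset K$ such that $Z=L/K^*$ is diffeomorphic to a Euclidean space. If $\dim Z=\dim Y_s$, then $Y_s\to Z$ is a connected covering and so a homeomorphism. Hence $\dim Z<\dim Y_s$. Give $Z$ an invariant Riemannian metric. It is then quasi-isometric to $Y_s$.

Let $j_n\to_\omega\infty$ so slowly that $j_ns_n\le_\omega s_n'$ and that $Y_{js}$ is the ultralimit of the spaces $Y_s/j_n$. Then $Y_{js}$ is bi-Lipschitz homeomorphic to the ultralimit of the $Z/j_n$, which therefore belongs to $\MM$. Proposition \ref{prop:semi} gives $\dim Y_{js}\le\dim Z$, and Proposition \ref{prop:range} (i) gives $\dim Y_{s'}\le\dim Y_{js}$.
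\end{proof}

Say that a map $\sigma$ from a topological space to a metric space is \emph{$r$-continuous} if each point $x$ has a neighbourhood that is mapped into the closed $r$-ball about $\sigma(x)$. This property can be checked separately on the members of a finite closed cover. Write $I=[0,1]^k$.

\begin{lemma}\label{lem:refine}
Let $s$ be a scale between $a$ and $b$ such that $Y_s$ is contractible. Then there is $C$ such that, for almost every $n$, every $s_n$-continuous map $I\to G_n$ is within uniform distance $Cs_n$ of an $(s_n/2)$-continuous map.
\end{lemma}
\begin{proof}
We measure distances in $G_n$ in units of $s_n$. We first claim that for each $R$ there is $R'\ge R$, and for each $\eps>0$ there is $\delta(R,\eps)\in(0,\eps)$, with the following property. For almost every $n$, every $\delta(R,\eps)$-continuous map $f$ from the boundary of a simplex to a ball $B(x,R)\subset G_n$ extends to an $\eps$-continuous map from the simplex to $B(x,R')$.

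By homogeneity we may take $x=1$. Let $\chi:[0,1]\times Y_s\to Y_s$ be a homotopy from the identity to a constant map. On $[0,1]\times B(o,R+1)$ it is bounded and uniformly continuous. Let $\alpha_n:G_n\to Y_s$ and $\beta_n:Y_s\to G_n$ be pointed GH-approximations that are almost inverse to one another, with errors $o_\omega(1)$ on bounded sets. Let $z_0$ be the barycentre of the simplex. For $z$ in the boundary and $0<t\le1$, send $(1-t)z+tz_0$ to $\beta_n\chi(t,\alpha_nf(z))$. This proves the claim.

Put $R_0=0$ and $R_{j+1}=(R_j+2)'+2$. Then put $\eps_k=\frac12$ and, working downwards, $\eps_j=\delta(R_j+2,\eps_{j+1})$. Given a $1$-continuous map $\sigma:I\to G_n$, triangulate $I$ so finely that the image of each simplex has diameter at most $2$. Set $\sigma'=\sigma$ on the vertices. Suppose that $\sigma'$ has been defined on the $j$-skeleton, and that it is $\eps_j$-continuous and within $R_j$ of $\sigma$ there. It maps the boundary of a $(j+1)$-simplex with a vertex $x$ into $B(\sigma(x),R_j+2)$. So the claim extends it to the $(j+1)$-skeleton, where it is $\eps_{j+1}$-continuous and within $R_{j+1}$ of $\sigma$. We may take $C=R_k$.
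\end{proof}

\begin{lemma}\label{lem:cube}
If $Y_s$ is contractible for every scale $s$ between $a$ and $b$, then $\mu(S_n^{b_n})\gg_\omega(b_n/a_n)^k\mu(S_n^{a_n})$.
\end{lemma}
\begin{proof}
We may assume that $a_n=o_\omega(b_n)$. For each $n$, choose $s_n\in[a_n,b_n]$ to be the integer at which the best constant in Lemma \ref{lem:refine} is largest, allowing the value $\infty$. Applying the lemma to this scale, we get one constant $C\ge1$ that, for almost every $n$, works for all integers in $[a_n,b_n]$.

Embed $I$ in the ball of radius $\frac14$ about the base point of the manifold $Y_b$. Opposite faces are then at distance at least $5c$, for some $c\in(0,\frac14)$. Composing with GH-approximations gives $o_\omega(b_n)$-continuous maps $I\to G_n$. Let $r$ be the largest power of $2$ that is at most $cb_n/2C$. Refine these maps at $r,r/2,r/4,\dots$ in turn, for as long as these numbers are at least $a_n$. The total displacement is at most $2Cr\le cb_n$. For almost every $n$ we obtain an $a_n$-continuous map $\sigma:I\to S_n^{3b_n/4}$ that takes opposite faces to sets at distance at least $2cb_n$.

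Define $f:G_n\to\R^k$ by $f_i(g)=d_{S_n}(g,\sigma(\{t_i=0\}))$. This map is $1$-Lipschitz for the supremum norm. So $f\circ\sigma$ is $a_n$-continuous, and a partition of unity gives a continuous map $\tilde f:I\to\R^k$ within $a_n$ of it. We have $\tilde f_i\le a_n$ on $\{t_i=0\}$ and $\tilde f_i\ge2cb_n-a_n$ on $\{t_i=1\}$. By the Poincar\'e--Miranda theorem, the image of $\tilde f$ contains $[a_n,2cb_n-a_n]^k$.

Take a grid of spacing $5a_n$ in this box. For each grid point choose $g\in\sigma(I)$ with $f(g)$ within $a_n$ of it. This gives $\gg_\omega(b_n/a_n)^k$ elements $g$ at mutual distance at least $3a_n$. The sets $gS_n^{a_n}$ are disjoint and lie in $S_n^{b_n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:range} (ii)]
Call two scales \emph{comparable} if their ratio is bounded above and below along $\omega$. The limits $Y_s$ with $s$ between $a$ and $b$ have bounded dimension. So by Lemma \ref{lem:drop}, the scales at which $Y_s$ is not contractible fall into finitely many comparability classes. Cut the range at one representative of each class. It is enough to prove the inequality on each of the finitely many pieces, and by part (i) the limit at the top of each piece has dimension at least $k$. We may therefore assume that $Y_s$ is contractible whenever $s_n/a_n\to_\omega\infty$ and $b_n/s_n\to_\omega\infty$. We may also assume that $a_n=o_\omega(b_n)$, since otherwise there is nothing to prove.

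Put $\theta_n=(a_n/b_n)^k\mu(S_n^{b_n})/\mu(S_n^{a_n})$, and suppose that $\theta_n\to_\omega0$. Choose integers $\tau_n\to_\omega\infty$ so slowly that $\tau_n^2a_n=o_\omega(b_n)$ and $\theta_n\tau_n^{2k}\to_\omega0$. By part (i), Lemma \ref{lem:cube} applies to the range from $\tau_na_n$ to $\lfloor b_n/\tau_n\rfloor$. It gives $\theta_n\gg_\omega\tau_n^{-2k}$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bft} I. Benjamini, H. Finucane and R. Tessera. On the scaling limit of finite vertex transitive graphs with large diameter, \textit{Combinatorica} \textbf{37} (2017), 333--374.

\bibitem{ber} V. N. Berestovskii. Homogeneous manifolds with an intrinsic metric I, II, \textit{Sibirsk. Mat. Zh.} \textbf{29}(6) (1988), 17--29, and \textbf{30}(2) (1989), 14--28.

\bibitem{br} E. Breuillard. Geometry of locally compact groups of polynomial growth and shape of large balls, \textit{Groups Geom. Dyn.} \textbf{8} (2014), 669--732.

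\bibitem{bgt} E. Breuillard, B. Green and T. Tao. The structure of approximate groups, \textit{Publ. Math. IHES} \textbf{116} (2012), 115--221.

\bibitem{bt} E. Breuillard and M. Tointon. Nilprogressions and groups with moderate growth, \textit{Adv. Math.} \textbf{289} (2016), 1008--1055.

\bibitem{carolino} P. K. Carolino. \textit{The structure of locally compact approximate groups}, PhD thesis, UCLA (2015).

\bibitem{egs} N. Eldredge, M. Gordina and L. Saloff-Coste. Left-invariant geometries on $\mathrm{SU}(2)$ are uniformly doubling, \textit{Geom. Funct. Anal.} \textbf{28} (2018), 1321--1367.

\bibitem{ellis} R. Ellis. Locally compact transformation groups, \textit{Duke Math. J.} \textbf{24} (1957), 119--125.

\bibitem{gromov} M. Gromov. Groups of polynomial growth and expanding maps, \textit{Publ. Math. IHES} \textbf{53} (1981), 53--73.

\bibitem{gui} Y. Guivarc'h. Croissance polynomiale et p\'eriodes des fonctions harmoniques, \textit{Bull. Soc. Math. France} \textbf{101} (1973), 333--379.

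\bibitem{hs} N. Hindman and D. Strauss. \textit{Algebra in the Stone--\v Cech compactification}, de Gruyter (1998).

\bibitem{hochschild} G. Hochschild. \textit{The structure of Lie groups}, Holden-Day (1965).

\bibitem{hr1} E. Hrushovski. Stable group theory and approximate subgroups, \textit{J. Amer. Math. Soc.} \textbf{25} (2012), 189--243.

\bibitem{hr2} E. Hrushovski. Beyond the Lascar group, arXiv:2011.12009.

\bibitem{jenkins} J. W. Jenkins. Growth of connected locally compact groups, \textit{J. Funct. Anal.} \textbf{12} (1973), 113--127.

\bibitem{kp} K. Krupi\'nski and A. Pillay. Generalized locally compact models for approximate groups, arXiv:2310.20683.

\bibitem{ledonne} E. Le Donne. \textit{Metric Lie groups. Carnot--Carath\'eodory spaces from the homogeneous viewpoint}, arXiv:2410.07291.

\bibitem{mw} J.-C. Massicot and F. O. Wagner. Approximate subgroups, \textit{J. \'Ec. polytech. Math.} \textbf{2} (2015), 55--63.

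\bibitem{mitchell} J. Mitchell. On Carnot--Carath\'eodory metrics, \textit{J. Differential Geom.} \textbf{21} (1985), 35--45.

\bibitem{mz} D. Montgomery and L. Zippin. \textit{Topological transformation groups}, Interscience (1955).

\bibitem{nsz} J. N\'u\~nez-Zimbr\'on, J. Santos-Rodr\'iguez and S. Zamora. Non-collapsed eGH convergence and dimension, arXiv:2509.22821.

\bibitem{pansu} P. Pansu. Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es, \textit{Ergodic Theory Dynam. Systems} \textbf{3} (1983), 415--445.

\bibitem{sanders} T. Sanders. On a nonabelian Balog--Szemer\'edi-type lemma, \textit{J. Aust. Math. Soc.} \textbf{89} (2010), 127--132.

\bibitem{tt} R. Tessera and M. Tointon. Scaling limits of Cayley graphs with polynomially growing balls, arXiv:1711.08295.

\bibitem{tt.trof} R. Tessera and M. Tointon. A finitary structure theorem for vertex-transitive graphs of polynomial growth, \textit{Combinatorica} \textbf{41} (2021), 263--298.

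\bibitem{tt.balls} R. Tessera and M. Tointon. Balls in groups: volume, structure and growth, arXiv:2403.02485.

\bibitem{zamora} S. Zamora. Limits of almost homogeneous spaces and their fundamental groups, arXiv:2007.01985.

\bibitem{zamora2} S. Zamora. Convergence of symmetries: nilpotency, dimension, and perfectness, arXiv:2608.30990.

\end{thebibliography}
\end{document}
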